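\documentclass{amsart}
\usepackage{amssymb}
\title{$\omega_1$-strongly compact cardinals and the reflection of metrizability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{problem}{{\bf Problem}}

\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\hfill$\Box$\vspace{0.15in}}
\newcommand{\game}{{\sf C}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\dom}{\operatorname{dom}}

\begin{document}
\begin{abstract}
We prove that, if no weakly Mahlo cardinal is at most the continuum, then non-metrizability of first countable spaces reflects to subspaces of size less than $\kappa$ exactly when $\kappa$ is $\omega_1$-strongly compact. In ZFC no such reflection occurs below the least weakly Mahlo cardinal.
\end{abstract}
\maketitle

Say that an uncountable cardinal $\kappa$ \emph{reflects metrizability} if a first countable space is metrizable whenever all its subspaces of cardinality less than $\kappa$ are. The problem of locating these cardinals goes back to P.~Hamburger, who asked about $\aleph_2$, and to W.G.~Fleissner, who raised the parallel question for the collectionwise Hausdorff property; see \cite{Fuchino} and \cite{Watson}. Hajnal and Juh\'asz \cite{HJ} built counterexamples from non-reflecting stationary sets, so in ${\mathbf L}$ no cardinal reflects metrizability. Further consistent counterexamples are in \cite{BL} and \cite{LL}. In the other direction, Shelah \cite{Shelah} showed that after a supercompact cardinal is collapsed to $\aleph_2$, failure of the collectionwise Hausdorff property reflects to size $\aleph_1$ in first countable spaces that are locally of size at most $\aleph_1$. Dow, Tall and Weiss \cite{DTW} showed that $2^{\aleph_0}$ reflects metrizability once supercompact many Cohen reals are added.

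An uncountable cardinal $\kappa$ is \emph{$\omega_1$-strongly compact} if every $\kappa$-complete filter, on any set, extends to a $\sigma$-complete ultrafilter. These cardinals give the best known upper bound:

\begin{theorem}[J. Bagaria and M. Magidor \cite{BM}]\label{bm} Every $\omega_1$-strongly compact cardinal reflects metrizability.
\end{theorem}

The published counterexamples depend on hypotheses beyond ZFC. They leave open whether, with a small continuum, large cardinals can be collapsed so as to bring this bound down. We show that this is impossible. Theorem \ref{main} says that the converse of Theorem \ref{bm} holds for every $\kappa$ such that no cardinal $\le\min\{\kappa,2^{\aleph_0}\}$ is weakly Mahlo. Thus under CH, or under $2^{\aleph_0}=\aleph_2$, the least cardinal reflecting metrizability is precisely the least $\omega_1$-strongly compact cardinal. The model of Dow, Tall and Weiss shows that some restriction on the continuum is necessary.

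Section 1 introduces a game $\game(F)$ for a filter $F$ and relates it to the ideal game. In Section 2 we attach to $F$ a Moore space whose small subspaces are metrizable, and which can be metrizable only if TWO has a winning tactic in $\game(F)$. Section 3 contains three lemmas on countable elementary submodels. They are used in Section 4 to prove Theorem \ref{tactic}, which turns a winning tactic into a $\sigma$-complete ultrafilter. The consequences for reflection are drawn in Section 5.

A regular uncountable cardinal is \emph{weakly Mahlo} if the regular cardinals below it form a stationary set. A space is \emph{collectionwise Hausdorff} if the points of each closed discrete set have pairwise disjoint neighborhoods. All filters and ideals are proper. Standard set theory is as in \cite{Jech}.

\section*{Related work and sources of the method}

A related game appears in Scheepers' paper \cite{Scheepers}. There, sequences of neighborhoods of points are translated into moves of a game on an ideal, and a winning tactic for TWO yields a topological cardinality bound. Our implications run in the opposite direction: a topological bound yields a winning tactic, and the tactic yields a large cardinal. The linked pairs of Section 1 are a form of Dow's endowments \cite{DTW}. Spaces in which isolated points code the conflicts between pairs of neighborhoods are standard; see \cite{LL}. The idea of taking all functions into $\omega$ as points comes from the graphs of Erd\H{o}s and Hajnal \cite{EH}. The first part of the proof of Lemma \ref{witness} is the familiar analysis of the least new ordinal in an elementary extension.

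\section{The ideal game and a game on covers.}

Let $F$ be a $\sigma$-complete filter on a set $I$. An \emph{$F$-cover} is a function $h$ with values in $\omega$ whose domain belongs to $F$. We think of it as the increasing sequence of sets
\[
 [h\le n]=\{i\in\dom h: h(i)\le n\},\qquad n<\omega .
\]
The game $\game(F)$ has an inning for each $j<\omega$. In inning $j$ player ONE chooses an $F$-cover $h_j$, and then player TWO chooses $n_j<\omega$. TWO wins if some point of $I$ belongs to $[h_j\le n_j]$ for infinitely many $j$. A \emph{tactic} for TWO is a strategy that looks only at ONE's latest move. So a winning tactic is a function $\tau$ from $F$-covers to $\omega$ such that no sequence of the form $([h_j\le\tau(h_j)]:j<\omega)$ is point-finite.

In the ideal game ${\sf G}(J)$ of \cite{GJM} the players alternately choose the terms of a decreasing $\omega$-sequence of sets outside the ideal $J$, ONE moving first. TWO wins if the intersection is nonempty. The hypothesis used in \cite{Scheepers} implies that TWO has a winning strategy in ${\sf G}(J)$, and this carries over to our game:

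\begin{lemma}\label{strategy} Let $J$ be a $\sigma$-complete ideal on $I$ with dual filter $F$. If TWO has a winning strategy in ${\sf G}(J)$, then TWO has a winning strategy in $\game(F)$.
\end{lemma}
\pf Put $T_{-1}=I$. Suppose $T_{j-1}\notin J$ is given and ONE plays $h_j$. By $\sigma$-completeness TWO can choose $n_j$ with $T_{j-1}\cap[h_j\le n_j]\notin J$. Treat this set as ONE's next move in ${\sf G}(J)$, and let $T_j$ be the reply of the winning strategy. A point of $\bigcap_jT_j$ lies in every $[h_j\le n_j]$. \epf

Topology will supply more than a strategy. Call a pair $(\sigma,\tau)$ of functions from $F$-covers to $\omega$ a \emph{linked pair} for $F$ if
\[
 [g\le\sigma(g)]\cap[h\le\tau(h)]\neq\emptyset\quad\mbox{for all $F$-covers $g$ and $h$.}
\]

\begin{lemma}\label{linked} If $F$ extends to a $\sigma$-complete ultrafilter, then $F$ has a linked pair. If $(\sigma,\tau)$ is a linked pair for $F$, then $\tau$ is a winning tactic in $\game(F)$.
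\end{lemma}
\pf For the first statement let $\sigma(h)=\tau(h)$ be the least $n$ such that $[h\le n]$ is in the ultrafilter. For the second, suppose that the sets $L_j=[h_j\le\tau(h_j)]$ form a point-finite sequence. For $i\in I$ let $g(i)$ be the least $m$ such that $i\notin L_j$ for all $j\ge m$. Then $g$ is an $F$-cover and $[g\le\sigma(g)]$ is disjoint from $L_{\sigma(g)}$, a contradiction. \epf

\section{The Moore space of a filter.}

Let $F$ be a $\sigma$-complete filter on an infinite set $I$, and let $\mathcal{C}$ be the set of all $F$-covers. Let $P$ be the set of quadruples $(g,m,h,n)$ such that $g,h\in\mathcal{C}$, $m,n<\omega$ and $[g\le m]\cap[h\le n]=\emptyset$. The space $X_F$ is the disjoint union of $P$ and the two \emph{sides} $\mathcal{C}\times\{0\}$ and $\mathcal{C}\times\{1\}$. Points of $P$ are isolated. The other points have the basic neighborhoods
\begin{align*}
 U_k(g,0)&=\{(g,0)\}\cup\{(g,m,h,n)\in P: h\in\mathcal{C},\ m\ge k,\ n<\omega\},\\
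 U_k(h,1)&=\{(h,1)\}\cup\{(g,m,h,n)\in P: g\in\mathcal{C},\ m<\omega,\ n\ge k\},
\end{align*}
for $k<\omega$. Basic neighborhoods of distinct points on the same side are disjoint. For opposite sides we have
\begin{equation}\label{meet}
 U_k(g,0)\cap U_l(h,1)=\emptyset\quad\mbox{if, and only if,}\quad[g\le k]\cap[h\le l]\neq\emptyset .
\end{equation}

\begin{lemma}\label{space} $X_F$ is a zero-dimensional Moore space of cardinality at most $2^{|I|}$.
\begin{enumerate}
\item[(a)] If $F$ is $\kappa$-complete, then every subspace of $X_F$ of cardinality less than $\kappa$ is metrizable.
\item[(b)] The following are equivalent: $X_F$ is metrizable; $X_F$ is normal; $X_F$ is collectionwise Hausdorff; $F$ has a linked pair.
\end{enumerate}
\end{lemma}
\pf The cardinality bound is clear. Since $\bigcap_kU_k(x)=\{x\}$ for each $x\notin P$, the space is ${\sf T}_1$. Let $g\in\mathcal{C}$. As $F$ is $\sigma$-complete, for all large $k$ the set $[g\le k]$ meets every member of $F$. For such $k$ and any $h\in\mathcal{C}$ it meets some $[h\le l]$, so $U_k(g,0)$ is closed by (\ref{meet}). The other side is symmetric. Hence $X_F$ is zero-dimensional, and in particular regular.

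Let $\mathcal{G}_k$ consist of the sets $U_k(x)$, $x\notin P$, and the singletons of points of $P$. The star of $x\notin P$ in $\mathcal{G}_k$ is $U_k(x)$. The star of $(g,m,h,n)\in P$ is a singleton once $k>m,n$. So $(\mathcal{G}_k:k<\omega)$ is a development.

Each $U_0(x)$ is metrizable. Indeed, give $x$ weight $0$ and each point of $U_k(x)\setminus U_{k+1}(x)$ weight $2^{-k}$, and let the distance between distinct points be the larger of their weights. Now suppose that $Y\subseteq X_F$ and that the points $x\in Y\setminus P$ have pairwise disjoint neighborhoods $U_{k(x)}(x)$. Then $Y$ is partitioned into the relatively open sets $Y\cap U_{k(x)}(x)$ and some isolated points. So $Y$ is a topological sum of metrizable spaces, and is metrizable.

For (a), let $|Y|<\kappa$. Choose a point $i$ lying in $\dom h$ for every $(h,\varepsilon)\in Y\setminus P$, and put $k(h,\varepsilon)=h(i)$. By (\ref{meet}) the preceding paragraph applies.

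For (b), a linked pair $(\sigma,\tau)$ lets us apply that paragraph to $Y=X_F$, with $k(g,0)=\sigma(g)$ and $k(h,1)=\tau(h)$. A metrizable space is normal and collectionwise Hausdorff. The two sides are disjoint closed sets, and their union is closed and discrete. So either of these two properties gives disjoint open sets containing the two sides. Basic neighborhoods chosen inside these open sets define a linked pair, by (\ref{meet}). \epf

\section{Witnesses over countable models.}

Fix a regular uncountable cardinal $\Theta$ and write $H=H(\Theta)$. A \emph{model} is a countable elementary submodel of $(H,\in)$. Recall that each model is an element of $H$, and that a countable element of a model is a subset of it.

Let $M$ be a model, $\theta$ an infinite regular cardinal and $X$ a set of ordinals. We say that $X$ \emph{$\theta$-escapes} a set $A$ \emph{over} $M$ if some initial segment of $X$ is not a subset of $A$, but is a subset of some $B\in M$ with $|B|<\theta$. If so, then $X$ also $\theta$-escapes $A$ over every larger model. We call $X$ a \emph{$\theta$-witness over $M$} if it $\theta$-escapes, over $M$, every $A\in M$ with $|A|\le\theta$.

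The first lemma is the only place where weakly Mahlo cardinals enter.

\begin{lemma}\label{witness} Let $M\subseteq M'$ be models, and let $\chi\in M$ be a cardinal such that no cardinal $\le\chi$ is weakly Mahlo. If $M\cap\chi\neq M'\cap\chi$, then there are a regular $\theta\in M$ and an $X\in M'$ such that $X$ is a $\theta$-witness over $M$.
\end{lemma}
\pf Let $\beta$ be the least ordinal in $M'\setminus M$, so that $\beta<\chi$. Let $\lambda\le\chi$ be the least ordinal of $M$ above $\beta$. We shall repeatedly use
\begin{equation}\label{gap}
 M'\cap\beta\subseteq M\quad\mbox{and}\quad M\cap\lambda\subseteq\beta .
\end{equation}
Note that $\beta$ is an infinite limit ordinal.

First, $\lambda$ is a regular cardinal. Otherwise $M$ contains an ordinal $\rho<\lambda$ and a cofinal map $\varphi:\rho\rightarrow\lambda$. Then $\rho<\beta$, so the least $\xi$ with $\varphi(\xi)\ge\beta$ belongs to $M'\cap\beta$, and hence to $M$. Thus $\varphi(\xi)\in M\cap\lambda$, contrary to (\ref{gap}).

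As $\lambda$ is uncountable and not weakly Mahlo, $M$ contains a club $E\subseteq\lambda$ with no regular cardinal in it. If $\eta=\sup(E\cap\beta)$ were less than $\beta$, then $\eta\in M$, and the first element of $E$ above $\eta$ would be in $M\cap\lambda$ but not below $\beta$. So $\beta\in E$, and $\theta=\cf(\beta)$ is less than $\beta$. By (\ref{gap}), $\theta\in M$. Choose $C\in M'$ cofinal in $\beta$ and of order type $\theta$. Call a set \emph{small} if it is a subset of some $B\in M$ with $|B|<\theta$.

\smallskip
\noindent\emph{Case 1: $C\cap\alpha$ is small for every $\alpha\in M\cap\beta$.} Take $X=C$. Let $A\in M$ with $|A|\le\theta$. Then $\sup(A\cap\lambda)$ is in $M\cap\lambda$, so it is below $\beta$. The first element $\gamma$ of $C$ above it lies in $M'\cap\beta\subseteq M$. The initial segment $C\cap(\gamma+1)$ is small and is not a subset of $A$.

\smallskip
\noindent\emph{Case 2: Otherwise.} Let $\alpha$ be the least element of $M\cap\beta$ such that $C\cap\alpha$ is not small, and take $X=C\cap\alpha$. Then $X\in M'$, $X\neq\emptyset$ and $|X|<\theta$. Let $A\in M$ with $|A|\le\theta$.

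Suppose that $X\subseteq A$, and let $b\in M$ map $\theta$ onto $A$. The least $\zeta$ with $X\subseteq b[\zeta]$ is less than $\theta$ and lies in $M'$, hence in $M$. Then $b[\zeta]\in M$ shows that $X$ is small, a contradiction.

So $\gamma=\min(X\setminus A)$ exists, and it lies in $M'\cap\beta\subseteq M$. By the minimality of $\alpha$ the set $X\cap\gamma=C\cap\gamma$ is small. Hence the initial segment $X\cap(\gamma+1)$ is small, and it is not a subset of $A$. \epf

The next two lemmas give ways of choosing models that have no witness in common.

\begin{lemma}\label{countable} If $M\in M'$ are models, then no set is an $\omega$-witness over both.
\end{lemma}
\pf Let $X$ be an $\omega$-witness over $M$. If a finite initial segment $s$ of $X$ is a subset of $M$, then $s\in M$, and since $X$ escapes $s$ the next element of $X$ is also in $M$. By induction every finite initial segment of $X$ is a subset of $M$. So $X$ does not $\omega$-escape the countable set $M\in M'$ over $M'$. \epf

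For uncountable $\theta$ we need a kind of $\Delta$-system, obtained for several cardinals at once and without any assumption on cardinal arithmetic.

\begin{lemma}\label{delta} Let $\theta_1<\cdots<\theta_d<\Theta$ be uncountable regular cardinals, and for $j<\omega$ let $S_j$ be a stationary set of models. Then there are $N_j\in S_j$ such that, for each $r$, every set is a $\theta_r$-witness over $N_j$ for at most one $j$.
\end{lemma}
\pf For a model $N$ put
\[
 T_r(N)=\bigcup\{B\in N:|B|<\theta_r\}.
\]
This is a subset of $H$ of cardinality less than $\theta_r$. Throughout the proof $W_r$ denotes a subset of $H$ of cardinality at most $\theta_r$. Note that $W_r\in H$. We shall find $W_1,\dots,W_d$ and $N_j\in S_j$ such that for each $r$:
\begin{enumerate}
\item[(i)] each $N_j$ has an element $A\supseteq W_r$ with $|A|\le\theta_r$;
\item[(ii)] the sets $T_r(N_j)\setminus W_r$, $j<\omega$, are pairwise disjoint.
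\end{enumerate}
This suffices. For suppose $X$ is a $\theta_r$-witness over $N_j$. By (i) some initial segment of $X$ is a subset of $T_r(N_j)$ but not of $W_r$. Thus $\min(X\setminus W_r)$ exists and belongs to $T_r(N_j)\setminus W_r$. By (ii) this determines $j$.

Let $Z=\prod_jS_j$. For $z\in Z$ put $T_r(z)=\bigcup_jT_r(z(j))$; this set also has cardinality less than $\theta_r$. Let $Z(W_1,\dots,W_d)$ be the set of $z\in Z$ whose terms satisfy (i) for all $r$. It is nonempty, because each $S_j$ has a member containing $W_1,\dots,W_d$ as elements. It decreases when the $W_r$ increase.

Given $W_1,\dots,W_r$, call $Y\subseteq Z$ \emph{$r$-free} if, whenever $s_l\subseteq H\setminus W_l$ and $|s_l|<\theta_l$ for $1\le l\le r$, there is $z\in Y$ with $T_l(z)\cap s_l=\emptyset$ for $1\le l\le r$. Thus $0$-free means nonempty. Put $\theta_0=\aleph_0$.

\smallskip
\noindent{\bf Claim 1.} \emph{An $r$-free set $Y$ has an $r$-free subset of cardinality at most $\theta_r$.}

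This is clear for $r=0$. Let $r\ge1$ and assume it for $r-1$. For each $s\subseteq H\setminus W_r$ with $|s|<\theta_r$, the set $\{z\in Y:T_r(z)\cap s=\emptyset\}$ is $(r-1)$-free. So we can recursively choose $(r-1)$-free sets $Y_\xi\subseteq Y$, $\xi<\theta_r$, of cardinality at most $\theta_{r-1}$, such that the sets
\[
 Q_\xi=\bigcup\{T_r(z):z\in Y_\xi\}\setminus W_r
\]
are pairwise disjoint. At stage $\xi$ we use $s=\bigcup_{\eta<\xi}Q_\eta$, which has cardinality less than $\theta_r$ by regularity. Any $s_r\subseteq H\setminus W_r$ of cardinality less than $\theta_r$ misses some $Q_\xi$, and then it misses $T_r(z)$ for all $z\in Y_\xi$. Hence $\bigcup_\xi Y_\xi$ is $r$-free.

\smallskip
\noindent{\bf Claim 2.} \emph{For each $r\le d$ there are $W_1,\dots,W_r$ such that $Z(W_1,\dots,W_d)$ is $r$-free for every choice of $W_{r+1},\dots,W_d$.}

This too is clear for $r=0$. Let $W_1,\dots,W_{r-1}$ work for $r-1$, and suppose that no $W_r$ extends them as required. By recursion on $\xi<\theta_r$ put $W_r^\xi=\bigcup_{\eta<\xi}s_r^\eta$, and choose $W_{r+1}^\xi,\dots,W_d^\xi$ together with sets $s_1^\xi,\dots,s_r^\xi$ showing that
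\[
 Z_\xi=Z(W_1,\dots,W_{r-1},W_r^\xi,\dots,W_d^\xi)
\]
is not $r$-free with respect to $W_1,\dots,W_{r-1},W_r^\xi$. The sets $s_r^\xi$ are pairwise disjoint. For $l\ge r$ put $W_l^*=\bigcup_{\xi<\theta_r}W_l^\xi$, so that $|W_l^*|\le\theta_l$.

The set $Z(W_1,\dots,W_{r-1},W_r^*,\dots,W_d^*)$ is $(r-1)$-free and is contained in every $Z_\xi$. By Claim 1 it has an $(r-1)$-free subset $Y$ with $|Y|\le\theta_{r-1}$. Then $\bigcup\{T_r(z):z\in Y\}$ has cardinality less than $\theta_r$, so it misses some $s_r^\xi$. For this $\xi$ choose $z\in Y$ with $T_l(z)\cap s_l^\xi=\emptyset$ for all $l<r$. Now $z\in Z_\xi$, and $T_l(z)\cap s_l^\xi=\emptyset$ for all $l\le r$. This contradicts the choice of the $s_l^\xi$ and proves the claim.

\smallskip
Fix $W_1,\dots,W_d$ as in Claim 2 for $r=d$. Given $N_0,\dots,N_{j-1}$, choose $z\in Z(W_1,\dots,W_d)$ such that, for each $r$, the set $T_r(z)$ misses $\bigcup_{k<j}T_r(N_k)\setminus W_r$. Put $N_j=z(j)$. Then (i) and (ii) hold. \epf

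\section{The hypothesis ``TWO has a winning tactic in $\game(F)$''.}

\begin{theorem}\label{tactic} Let $F$ be a $\sigma$-complete filter on an infinite set $I$. Assume that no cardinal $\le\min\{|I|,2^{\aleph_0}\}$ is weakly Mahlo. Then the following are equivalent:
\begin{enumerate}
\item $F$ extends to a $\sigma$-complete ultrafilter.
\item $X_F$ is metrizable.
\item TWO has a winning tactic in $\game(F)$.
\end{enumerate}
\end{theorem}
\pf Lemmas \ref{linked} and \ref{space} give (1)$\Rightarrow$(2)$\Rightarrow$(3). Suppose that (1) fails, and let $\tau$ be a tactic for TWO. We shall find a play in which $\tau$ loses.

Put $\chi=\min\{|I|,2^{\aleph_0}\}$ and take a regular $\Theta>2^{|I|}$. We consider only models containing $I$ and $\chi$; they form a club in $[H]^{\aleph_0}$. For each model $M$ fix an enumeration $M=\{a^M_m:m<\omega\}$. Put $D_M=\bigcap(F\cap M)$, which belongs to $F$. For $i\in I$ put
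\[
 t_M(i)=\{A\in M:A\subseteq I\mbox{ and }i\in A\}.
\]
The function $t_M$ takes at most $\chi$ values.

A \emph{test} is a pair $(\theta,f)$ in which $\theta$ is an infinite regular cardinal and $f$ is a function with domain $I$. Say that $i$ is \emph{tame over $M$} if there is no test $(\theta,f)\in M$ such that $f(i)$ is a $\theta$-witness over $M$. We first observe:
\begin{quote}
$(*)$ If $i$ is tame over $M$, and $f\in M$ is a function on $I$ with at most $\chi$ values, then $f(i)\in M$.
\end{quote}
To see this, let $M'=\{g(i):g\in M\mbox{ is a function with domain }I\}$. Constant functions show that $M\subseteq M'$. Every function from $I$ to $H$ is in $H$. So the elementarity of $M$ provides functions in $M$ that choose existential witnesses pointwise, and $M'$ is a model by the Tarski--Vaught criterion. Since $i$ is tame, Lemma \ref{witness} gives $M'\cap\chi=M\cap\chi$. Let $b\in M$ map $\chi$ onto the range of $f$. The least $\xi$ with $b(\xi)=f(i)$ is in $M'\cap\chi$, hence in $M$, and so $f(i)\in M$.

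\smallskip
\noindent\emph{Step 1: The covers.} For models $M$ and $N$ we define an $F$-cover $h=h_{M,N}$ with domain $D_M$. Let $i\in D_M$.

If $i$ is not tame over $M$, let $m$ be least such that $a^M_m$ is a test $(\theta,f)$ with $f(i)$ a $\theta$-witness over $M$. If $f(i)$ is also a $\theta$-witness over $N$, put $h(i)=m$. If not, let $m'$ be least such that $|a^N_{m'}|\le\theta$ and $f(i)$ does not $\theta$-escape $a^N_{m'}$ over $N$, and put $h(i)=\max\{m,m'\}$.

If $i$ is tame over $M$ and $t_M(i)\in N$, let $h(i)$ be the least $m'$ with $t_M(i)=a^N_{m'}$. If $i$ is tame over $M$ and $t_M(i)\notin N$, put $h(i)=0$.

\smallskip
\noindent\emph{Step 2: Pressing down.} Fix $M$. By the pressing down lemma there are $n(M)<\omega$, a finite set $q(M)$ and a stationary set $S_M$ of models such that for all $N\in S_M$,
\[
 \tau(h_{M,N})=n(M)\quad\mbox{and}\quad\{a^N_m:m\le n(M)\}=q(M).
\]
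Pressing down again, we get $n<\omega$, a finite set $e$ and a stationary set $S$ of models such that for all $M\in S$,
\[
 n(M)=n\quad\mbox{and}\quad\{a^M_m:m\le n\}=e .
\]

\smallskip
\noindent\emph{Step 3: The models $M_j$.} Let $M\in S$. Since $|q(M)|\le n+1$, we can choose $i_0(M),\dots,i_n(M)\in D_M$ such that every $i\in D_M$ with $t_M(i)\in q(M)$ satisfies $t_M(i)=t_M(i_l(M))$ for some $l$. Let $\mathcal{U}$ be an ultrafilter on $S$ containing $\{M\in S:a\in M\}$ for each $a\in H$. For $l\le n$ put
\[
 \mathcal{U}_l=\{A\subseteq I:\{M\in S:i_l(M)\in A\}\in\mathcal{U}\}.
\]
If $A\in F\cap M$ then $i_l(M)\in A$. So $\mathcal{U}_l$ is an ultrafilter extending $F$, and by our assumption it is not $\sigma$-complete. Hence there is $g_l:I\rightarrow\omega$ with $\{i:g_l(i)\ge j\}\in\mathcal{U}_l$ for all $j$. Let $g$ be the pointwise maximum of $g_0,\dots,g_n$.

Recursively choose $M_j\in S$, $j<\omega$, such that
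\begin{itemize}
\item $g\in M_j$, and $M_k,\,q(M_k)\in M_j$ for all $k<j$;
\item $g(i_l(M_j))\ge j$ for all $l\le n$.
\end{itemize}
This is possible because at each stage there are finitely many requirements, and each holds on a member of $\mathcal{U}$.

\smallskip
\noindent\emph{Step 4: The models $N_j$.} Let $\theta_1<\cdots<\theta_d$ list the uncountable cardinals that are first coordinates of tests in $e$. The sets
\[
 S_j=\{N\in S_{M_j}:\textstyle\bigcup_{k<\omega}M_k\subseteq N\}
\]
are stationary. Choose $N_j\in S_j$ by Lemma \ref{delta}, or arbitrarily if $d=0$.

\smallskip
\noindent\emph{Step 5: The play.} In inning $j$ ONE plays $h_{M_j,N_j}$, and $\tau$ answers with $n$. Fix $i\in I$. If $i\in[h_{M_j,N_j}\le n]$, then by Steps 1 and 2 one of the following holds:
\begin{enumerate}
\item[(A)] For some test $(\omega,f)\in e$, the set $f(i)$ is an $\omega$-witness over $M_j$.
\item[(B)] For some test $(\theta,f)\in e$ with $\theta>\omega$, the set $f(i)$ is a $\theta$-witness over $N_j$.
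\item[(C)] For some test $(\theta,f)\in e$, the set $f(i)$ is a $\theta$-witness over $M_j$, and there is $A\in q(M_j)$ with $|A|\le\theta$ which $f(i)$ does not $\theta$-escape over $N_j$.
\item[(D)] $i$ is tame over $M_j$ and $t_{M_j}(i)\notin N_j$.
\item[(E)] $i\in D_{M_j}$ and $t_{M_j}(i)\in q(M_j)$.
\end{enumerate}
We check that each alternative holds for only finitely many $j$. As $e$ is finite, we may fix the test in (A), (B) and (C).

Alternative (A) holds for at most one $j$ by Lemma \ref{countable}. So does (B), by Step 4.

Suppose (C) holds for both $j$ and $k$, where $j<k$, and let $A\in q(M_j)$ be as in (C) for $j$. Then $A\in M_k$, and $f(i)$ is a $\theta$-witness over $M_k$. So $f(i)$ does $\theta$-escape $A$ over $M_k$. Since $M_k\subseteq N_j$ it does so over $N_j$, a contradiction.

Suppose (D) holds for both $j$ and $k$, where $j<k$. The function $t_{M_j}$ belongs to $M_k$, and $i$ is tame over $M_k$. By $(*)$ we have $t_{M_j}(i)\in M_k\subseteq N_j$, a contradiction.

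Finally, suppose (E) holds for $j$. Then $t_{M_j}(i)=t_{M_j}(i_l(M_j))$ for some $l$. Every fibre of $g$ belongs to $M_j$, so $g(i)=g(i_l(M_j))\ge j$. Thus (E) can hold only for $j\le g(i)$.

No point therefore lies in infinitely many of the sets chosen by $\tau$, and ONE wins this play. \epf

In \cite{Scheepers} an ideal on $\omega_2$ does the work of a large cardinal. For the game $\game(F)$ such an ideal gives a winning strategy, but never a winning tactic:

\begin{corollary}\label{gapcor} If a measurable cardinal is consistent, then it is consistent that for some $\sigma$-complete filter $F$ on $\omega_2$, TWO has a winning strategy but no winning tactic in $\game(F)$.
\end{corollary}
\pf By \cite{GJM}, after a measurable cardinal is L\'evy collapsed to $\aleph_2$ there is a $\sigma$-complete ideal $J$ on $\omega_2$, containing all singletons, such that TWO has a winning strategy in ${\sf G}(J)$. Let $F$ be its dual filter. There is no nonprincipal $\sigma$-complete ultrafilter on $\omega_2$. Now apply Lemma \ref{strategy} and Theorem \ref{tactic}. \epf

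We do not know the exact content of a winning tactic when the hypothesis of Theorem \ref{tactic} fails. A positive answer to the following question would give a version of the theorem that is valid for every value of the continuum.

\begin{problem} Suppose TWO has a winning tactic in $\game(F)$. Must $F$ extend to a $\sigma$-complete filter whose dual ideal is $\omega_1$-saturated?
\end{problem}

\section{The continuum and the reflection of metrizability.}

We begin with the examples that come from the simplest filters.

\begin{corollary}\label{examples} Let $\kappa$ be an infinite cardinal. Assume that either
\begin{enumerate}
\item[(a)] no cardinal $\le\kappa$ is weakly Mahlo, or
\item[(b)] no cardinal $\le 2^{\aleph_0}$ is weakly Mahlo and no cardinal $\le\kappa$ is measurable.
\end{enumerate}
Then there is a zero-dimensional Moore space which is neither normal nor collectionwise Hausdorff, and all of whose subspaces of cardinality at most $\kappa$ are metrizable.
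\end{corollary}
\pf Let $F$ be the filter of co-bounded subsets of $\kappa^+$. It is $\kappa^+$-complete. Measurable cardinals are weakly Mahlo and successor cardinals are not. So in both cases no cardinal $\le\kappa^+$ is measurable, and $F$ does not extend to a $\sigma$-complete ultrafilter. In both cases the hypothesis of Theorem \ref{tactic} holds. Thus $X_F$ is not metrizable, and Lemma \ref{space} gives the rest. \epf

Allowing arbitrary filters gives the converse of Theorem \ref{bm}.

\begin{theorem}\label{main} Let $\kappa$ be an uncountable cardinal such that no cardinal $\le\min\{\kappa,2^{\aleph_0}\}$ is weakly Mahlo. Then the following are equivalent:
\begin{enumerate}
\item $\kappa$ is $\omega_1$-strongly compact.
\item $\kappa$ reflects metrizability.
\item Every zero-dimensional Moore space whose subspaces of cardinality less than $\kappa$ are metrizable is normal.
\item Every zero-dimensional Moore space whose subspaces of cardinality less than $\kappa$ are metrizable is collectionwise Hausdorff.
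\end{enumerate}
\end{theorem}
\pf The implication (1)$\Rightarrow$(2) is Theorem \ref{bm}, and (2) clearly implies both (3) and (4). Assume (3) or (4). By Corollary \ref{examples}(a) some cardinal $\le\kappa$ is weakly Mahlo. Our hypothesis then forces $\min\{\kappa,2^{\aleph_0}\}=2^{\aleph_0}$, so no cardinal $\le2^{\aleph_0}$ is weakly Mahlo.

Let $F$ be a $\kappa$-complete filter on a set $I$, which we may take to be infinite. By Lemma \ref{space}(a) the subspaces of $X_F$ of cardinality less than $\kappa$ are metrizable. So $X_F$ is normal or collectionwise Hausdorff, and by Lemma \ref{space}(b) it is metrizable. By Theorem \ref{tactic}, $F$ extends to a $\sigma$-complete ultrafilter. \epf

\begin{corollary}\label{number} If $\kappa$ reflects metrizability, then either $\kappa$ is $\omega_1$-strongly compact, or there is a weakly Mahlo cardinal $\le\min\{\kappa,2^{\aleph_0}\}$. In particular:
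\begin{enumerate}
\item[(a)] No cardinal below the least weakly Mahlo cardinal reflects metrizability.
\item[(b)] If no cardinal $\le2^{\aleph_0}$ is weakly Mahlo, as is the case under CH or $2^{\aleph_0}=\aleph_2$, then the cardinals that reflect metrizability are exactly the $\omega_1$-strongly compact cardinals.
\end{enumerate}
\end{corollary}
\pf The first statement and (b) follow from Theorem \ref{main}, and (a) follows from Corollary \ref{examples}(a). \epf

\section{Remarks.}

\noindent{\bf (1)} The hypotheses about weakly Mahlo cardinals cannot simply be dropped. Suppose $\kappa\le2^{\aleph_0}$ carries a countably additive probability measure, defined on all subsets and vanishing on points. Let $F$ be the filter of sets of measure one, and let $\tau(h)$ be the least $n$ such that $[h\le n]$ has measure greater than $1/2$. Then $(\tau,\tau)$ is a linked pair, but $F$ extends to no $\sigma$-complete ultrafilter. So the conclusion of Theorem \ref{tactic} fails for $F$. In the Cohen model of \cite{DTW} the continuum reflects metrizability and is not $\omega_1$-strongly compact, so the conclusion of Theorem \ref{main} fails there. We do not claim that ``weakly Mahlo'' is the best possible threshold, and we have not determined the least reflecting cardinal when the continuum is at or above that threshold.

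\smallskip
\noindent{\bf (2)} Bagaria and da Silva \cite{BS} proved that a non-normal first countable space has a non-normal subspace of cardinality less than the least $\omega_1$-strongly compact cardinal. By item (3) of Theorem \ref{main}, this bound is also optimal when no cardinal $\le2^{\aleph_0}$ is weakly Mahlo.

\smallskip
\noindent{\bf (3)} The bound in \cite{Scheepers} concerns spaces that stay Lindel\"of after countably closed forcing. Our examples show why a similar preservation hypothesis would be needed for metrizability. In the model of \cite{GJM} used for Corollary \ref{gapcor}, the algebra $\mathcal{P}(\omega_2)/J$ has a countably closed dense set of nonzero elements. A generic ultrafilter for this algebra contains some $[h\le n]$ for each ground model $F$-cover $h$, and so it defines a linked pair on these covers. By the proof of Lemma \ref{space}, the non-metrizable Moore space $X_F$ becomes metrizable in this countably closed extension.

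\end{document}
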